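\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm e}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathbb Y}
\newcommand{\pr}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title{Optimal Growth Gaps for Quotients by Confined Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform growth gap for quotients by confined subgroups in every statistically convex-cocompact action of an acylindrically hyperbolic group, and we find its optimal exponential rate in terms of the size of the confining set. When there are contracting elements, the bounds are optimal up to a constant factor. We also show that all these actions, including all word metrics, have purely exponential growth.
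\end{abstract}
\maketitle

\section{Introduction}

A subgroup is confined if its conjugates stay away from the trivial subgroup. Infinite normal subgroups are the basic examples. This paper asks how much growth is lost on passing to the quotient by a confined subgroup.

Throughout, $G$ is an acylindrically hyperbolic group acting by isometries on a geodesic metric space $(X,d)$ with basepoint $o$. Write $|g|=d(o,go)$ and $B(n)=\{g:|g|\le n\}$. The action is assumed \emph{proper}, meaning that each $B(n)$ is finite. Let $E(G)$ be the maximal finite normal subgroup of $G$.

\begin{defn}
A subgroup $H\le G$ is \emph{$R$-confined} if every conjugate of $H$ meets $B(R)\setminus E(G)$.
\end{defn}

Thus $H$ has a finite non-degenerate confining subset in the sense of \cite{DY24} exactly when it is $R$-confined for some $R$. For $Z\subseteq G$ and $H\le G$, put $|Hg|=\min_{h\in H}|hg|$ and
\[
\omega_Z=\limsup_{n\to\infty}\frac{\ln|Z\cap B(n)|}{n},\qquad
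\omega_{G/H}=\limsup_{n\to\infty}\frac{\ln|\{Hg:|Hg|\le n\}|}{n}.
\]
We abbreviate $\omega=\omega_G$ and study
\[
\gap(R)=\inf\{\omega-\omega_{G/H}: H\text{ is $R$-confined}\}.
\]

The inequality $\omega_{G/H}<\omega$ for infinite normal subgroups is the \emph{growth tightness} of Grigorchuk and de la Harpe \cite{GH}. It holds for hyperbolic groups \cite{AL} and for statistically convex-cocompact (SCC) actions with a contracting element \cite{ACT,Y}. SCC actions, recalled in \S\ref{ss:scc}, include all proper cobounded actions. Ding and Yang \cite{DY24} proved that $\gap(R)>0$ for SCC actions with a contracting element. More recently they proved growth tightness for every word metric on an acylindrically hyperbolic group, also for confined subgroups \cite{DY26b}, and showed that there is no gap common to all quotients \cite{DY26a}. These statements give no rate in $R$.

Our main result removes the contracting element from \cite{DY24} and determines the rate.

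\begin{thm}\label{main}
Let an acylindrically hyperbolic group $G$ have a proper SCC action on a geodesic metric space. There are $c,C>0$ such that the following hold for all large $R$.
\begin{enumerate}
\item $\gap(R)\ge cR^{-1}\e^{-\omega R}$.
\item If there is a contracting element, then $\gap(R)\ge c\,\e^{-\omega R}$. For some SCC action on a locally finite tree, also $\gap(R)\le C\e^{-\omega R}$.
\item If the action is cobounded, then $\gap(R)=\e^{-(\omega/2+o(1))R}$.
\item If the action is cobounded and has a contracting element, then
\[
c\,\e^{-\omega R/2}\le\gap(R)\le C\e^{-\omega R/2}.
\]
\end{enumerate}
\end{thm}

Since $\gap$ is non-increasing, it is positive for every $R$. Part (3) applies to every finite generating set of a mapping class group or of $\mathrm{Out}(F_n)$, whenever the group is acylindrically hyperbolic. Parts (2) and (4) are optimal up to constants, and all four parts have the optimal exponent. Without a contracting element, we do not know whether the factor $R^{-1}$ in (1) is needed, or whether (3) holds up to constants.

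\subsection{Applications to cogrowth and uniformly recurrent subgroups}
Confined subgroups satisfy $\omega_H+\omega_{G/H}/2\ge\omega$ for SCC actions on proper spaces with a contracting element \cite{CGYZ}, and for word metrics \cite{DY26a}. In both settings we obtain $\omega_H\ge(\omega+\gap(R))/2$ for $R$-confined $H$, with $\gap(R)$ bounded below as in Theorem~\ref{main}.

If $E(G)=1$, compactness shows that all members of a nontrivial uniformly recurrent subgroup are $R$-confined for one $R$. This gives the following.

\begin{cor}
Under the assumptions of Theorem~\ref{main}, let $E(G)=1$ and let $\mathcal U$ be a nontrivial uniformly recurrent subgroup. Then $\sup_{H\in\mathcal U}\omega_{G/H}<\omega$.
\end{cor}

\subsection{Purely exponential growth}
The proof needs a precise count of balls, which is of independent interest.

\begin{thm}\label{peg}
Every proper SCC action of an acylindrically hyperbolic group has purely exponential growth: $|B(n)|\asymp\e^{\omega n}$.
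\end{thm}

With a contracting element this is due to Yang \cite{Y}. For word metrics it is left open in \cite{DY26a,DY26b}, even for mapping class groups. The upper bound in \cite{DY26a} is $\e^{\omega n+o(n)}$. It is proved in \cite{DY26b} that purely exponential growth of a word metric on $G$ makes the conjugacy growth series transcendental. Hence the following conjecture of Antol\'in and Ciobanu \cite{AC} holds.

\begin{cor}
The conjugacy growth series of an acylindrically hyperbolic group is transcendental for every finite symmetric generating set.
\end{cor}

\subsection{Proof outline of Theorem~\ref{main}}

\subsubsection{\textbf{A free monoid}}
We find a free monoid $\Sigma\subset G$ with $G=F\Sigma F$ for a finite set $F$. Prefix codes in $\Sigma$ satisfy Kraft's inequality, which yields the upper bound in Theorem~\ref{peg}.

\subsubsection{\textbf{From Poincar\'e series to a gap}}
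If the Poincar\'e series of all the quotients are at most $\chi$ at some $s>\omega$, then their growth rates are at most $s-c/\chi$. It therefore suffices to beat the Poincar\'e series of $G$ by a constant factor at a single value of $s$.

\subsubsection{\textbf{Many short elements in a coset}}
For (1) we insert one loop of the quotient into a geodesic, in many different places. For (2)--(4) we exchange two paths that have the same endpoints in the quotient. In a cobounded action these paths can be the two halves of a loop, which accounts for the exponent $\omega/2$.

\medskip\noindent\textbf{Related works.}
Inserting loops is the idea of \cite{DY24}. The appendix of that paper, by Ding and Liu, gives a gap of order $R^{-1}\e^{-\omega R}$ in free groups. A quantitative result for normal subgroups of hyperbolic groups appears in \cite{Sab}. Our monoid rests on the exact projection axioms of \cite{BBFS}. Lemma~\ref{kraft}(2) is close to the count of forbidden elements by Fujiwara and Sela \cite{FS} and to the supporting hyperplane lemma of Choi and Seo \cite{CS}. Lemma~\ref{crit} is modelled on susceptibility inequalities in percolation \cite{AN}. Lemmas~\ref{visit}, \ref{slow} and \ref{green} are versions of superlinear divergence \cite{GS}, of the growth gap for short displacement \cite{DY26b}, and of the Greendlinger lemma for rotating families \cite{DGO}. We prove them in the form we need.

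\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{s:pre} constructs the monoid and proves the gap criterion and Theorem~\ref{peg}. Section~\ref{s:gen} proves part (1) of Theorem~\ref{main}. Section~\ref{s:con} proves the lower bounds in (2) and (4), and Section~\ref{s:cob} the lower bound in (3). Section~\ref{s:sharp} proves the upper bounds.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and convention}
The letters $c,C$ denote positive constants that depend only on the action and may change from line to line. A subscript such as $\epsilon$ indicates further dependence. Put $d(g,h)=|g^{-1}h|$ and
\[
\wt(S)=\sum_{g\in S}\e^{-\omega|g|},\qquad P(s)=\sum_{g\in G}\e^{-s|g|},\qquad P_{G/H}(s)=\sum_{Hg}\e^{-s|Hg|}.
\]
We call $\wt(S)$ the \emph{weight} of $S$. A factorization $g=g_1\cdots g_k$ is \emph{$L$-tight} if $\sum|g_i|\le|g|+L$. Note that $\omega>0$, since $G$ contains a nonabelian free group.

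\subsection{Statistically convex-cocompact actions}\label{ss:scc}
For $M_1\le M_2$, let $\mathcal O_{M_1,M_2}$ be the set of $g$ for which some geodesic from $N_{M_2}(o)$ to $N_{M_2}(go)$ has interior outside $N_{M_1}(Go)$. The action is \emph{SCC} if $\omega_{\mathcal O_{M_1,M_2}}<\omega<\infty$ for some $M_1,M_2$ \cite{Y}. We assume this from now on.

\begin{lem}\label{track}
There are $M>0$, $s_0\in(0,\omega)$ and a symmetric set $\mathcal O\subseteq G$ with $\sum_{v\in\mathcal O}\e^{-s_0|v|}<\infty$ such that the following holds. For each $g$ there are elements $1=g_0,\dots,g_m=g$ and times $0=t_0\le\dots\le t_m=|g|$ with
\[
g_{i-1}^{-1}g_i\in\mathcal O,\qquad t_i-t_{i-1}\ge1\ \ (i<m),\qquad \bigl|d(g_i,g_j)-|t_i-t_j|\bigr|\le M .
\]
If the action is cobounded, $\mathcal O$ can be taken finite.
\end{lem}

\begin{proof}
Let $\gamma$ be a geodesic from $o$ to $go$. Let $t_i$ be the first time $t\ge\min(t_{i-1}+1,|g|)$ with $\gamma(t)\in N_{M_1}(Go)$, and choose $g_io$ within $M_1$ of $\gamma(t_i)$. Considering the last visit to $N_{M_1}(Go)$ up to time $t_{i-1}+1$ shows that $g_{i-1}^{-1}g_i\in B(2M_1+1)(\mathcal O_{M_1,M_2}\cup\{1\})$. Let $\mathcal O$ consist of this set and its inverse. In the cobounded case take $N_{M_1}(Go)=X$.
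\end{proof}

Fix one such sequence for each $g$ and call it the \emph{track} of $g$. Left translation gives a track between any two elements.

We now pass to $G/E(G)$, giving each element the least length of a lift. This changes lengths by a bounded amount, so Lemma~\ref{track} persists and no growth rate changes. Images and preimages of $R$-confined subgroups are $R$-confined. The quotient is again acylindrically hyperbolic \cite[\S5]{Hull}. \emph{We therefore assume $E(G)=1$.} The space $X$ is used again only to obtain (P4) below.

\subsection{Projections}
Let $A=\langle f\rangle\le G$ be infinite cyclic. Suppose that $\pi:G\to\mathbb Z$ satisfies
\begin{enumerate}
\item[(P1)] $\pi(1)=0$, $\pi(f^ig)=i+\pi(g)$ for all $g$, and $\pi(gf^i)=\pi(g)$ for $g\notin A$.
\end{enumerate}
For a coset $Y=xA$ put
\[
\pi_Y(g)=xf^{\pi(x^{-1}g)},\qquad\pr{g,h}{Y}=\pi(x^{-1}h)-\pi(x^{-1}g).
\]
These do not depend on the choice of $x$. The bracket is $G$-invariant and additive: $\pr{g,h}Y=\pr{g,k}Y+\pr{k,h}Y$. By (P1), a coset $W\ne Y$ may be used as an argument.

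\begin{prop}\label{proj}
There are $f$, $\pi$ and an integer $\theta\ge1$ satisfying {\rm(P1)} and the following.
\begin{enumerate}
\item[(P2)] If $Y\ne W$ and $|\pr{W,g}Y|>\theta$, then $\pr{Y,g}W=0$.
\item[(P3)] For all $g,h$, only finitely many $Y$ have $|\pr{g,h}Y|>\theta$.
\end{enumerate}
If there is a contracting element, we can also arrange the following for some $D_0$.
\begin{enumerate}
\item[(P4)] $|f^i|+|f^j|\le|f^{i+j}|+D_0$ for $i,j\ge0$. If $|\pr{g,h}Y|>\theta$, then
\[
d(g,\pi_Y(g))+d(\pi_Y(g),\pi_Y(h))+d(\pi_Y(h),h)\le d(g,h)+D_0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ act acylindrically on a hyperbolic Cayley graph, and let $S$ be a non-elementary subgroup normalizing no nontrivial finite subgroup. By \cite[Lemma 5.6]{Hull}, $S$ contains a loxodromic $f$ whose maximal elementary subgroup $E(f)$ equals $\langle f\rangle$. In general we take $S=G$.

Nearest point projections between translates of the axis of $f$ satisfy the projection axioms of \cite{BBF}; see also \cite{DGO}. Transfer them to the cosets of $A$, with the metric of $\mathbb Z$. By \cite[Theorem 4.1 and Lemma 4.13]{BBFS}, a bounded equivariant change gives projections $\pi'$ and a constant $\theta$ with the following property. For distinct $Y,W,V$, if $\pi'_Y(W)\cup\pi'_Y(V)$ has diameter greater than $\theta$, then $\pi'_W(V)=\pi'_W(Y)$. Moreover, for given $W,V$ this happens for only finitely many $Y$. Set $\pi(f^i)=i$, and $\pi(g)=\min\{i:f^i\in\pi'_A(gA)\}$ for $g\notin A$. Then (P1)--(P3) hold; note that (P2) is trivial for $g\in Y\cup W$.

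Now let $h$ be contracting. It is loxodromic for an acylindrical action as above \cite{BBF,Osin}. The groups $E(h')$, for $h'$ conjugate to $h$, intersect in $E(G)$ \cite[Lemma 3.1]{DY24}. Two distinct ones have finite intersection, so finitely many independent conjugates $h_1,\dots,h_k$ suffice. High powers of the $h_i$ generate a free group $S$ whose nontrivial elements are all contracting \cite[\S2]{Y}. A finite subgroup normalized by $S$ lies in every $E(h_i)$, so it is trivial. Hence $f$ can be chosen contracting.

In this case use nearest point projections in $X$ between the axes $gE(f)o$. They also satisfy the projection axioms \cite[Theorem H]{BBF}, and they descend modulo $E(G)$. The axis is Morse, and a geodesic with a large projection to it passes near the projections of both of its endpoints. This gives (P4), after enlarging $\theta$.
\end{proof}

Let $\Y(g,h)=\{Y:|\pr{g,h}Y|>2\theta\}$. The next lemma follows \cite[\S\S2--3]{BBFS}.

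\begin{lem}\label{order}
\begin{enumerate}
\item If $Y\in\Y(g,h)$ and $W\ne Y$, then $\pr{g,Y}W=0$ or $\pr{Y,h}W=0$.
\item $\Y(g,h)$ is linearly ordered by: $Y<W\iff\pr{g,Y}W=0\iff\pr{W,h}Y=0$.
\item For any $k\in G$, all but at most two $Y\in\Y(g,h)$ satisfy $\pr{g,k}Y=0$ or $\pr{k,h}Y=0$.
\end{enumerate}
\end{lem}

\begin{proof}
One of $|\pr{g,W}Y|$ and $|\pr{W,h}Y|$ exceeds $\theta$, so (P2) gives (1). If also $W\in\Y(g,h)$, exactly one alternative in (1) holds, and the equivalence in (2) follows from (P2). If $Y<W<V$, then $\pr{Y,V}W=\pr{g,h}W$. So $\pr{W,V}Y=0$ by (P2), and $Y<V$. Finally, one of $|\pr{Y,k}W|$ and $|\pr{k,V}W|$ exceeds $\theta$. By (P2), $\pr{k,h}Y=0$ or $\pr{g,k}V=0$. Thus there cannot be three exceptions in (3).
\end{proof}

\subsection{A free monoid}
Property (P2) can be rewritten as
\begin{equation}\label{pp}
g\notin A,\quad|\pi(h)-\pi(g^{-1})|>\theta\quad\Longrightarrow\quad gh\notin A,\quad\pi(gh)=\pi(g).
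\end{equation}
Put $K=\theta+1$ and
\[
U^\pm=\{g\notin A:\pi(g)=\pm K\},\qquad \E=(U^-)^{-1},\qquad\Sigma=\{1\}\cup(U^+\cap\E).
\]
For $w\in\Sigma\setminus\{1\}$, \eqref{pp} gives
\begin{equation}\label{pp2}
\pi(h)\ge0\Longrightarrow wh\in U^+,\qquad\pi(h)\le0\Longrightarrow w^{-1}h\in U^- .
\end{equation}
So $\Sigma\setminus\{1\}$ is a semigroup. Write $x\prec y$ if $x^{-1}y\in\Sigma\setminus\{1\}$. This is a left-invariant strict partial order on $G$. Say that $g$ is \emph{beyond} $x$ if $g\in xU^+$, and \emph{before} $x$ if $g\in xU^-$. Define
\[
\C(g,h)=\{x\in G: g\text{ is before }x\text{ and }h\text{ is beyond }x\},\qquad\nu(g)=|\C(1,g)|.
\]

\begin{lem}\label{monoid}
\begin{enumerate}
\item Let $x\prec y$. An element beyond $y$ is beyond $x$, and an element before $x$ is before $y$. If also $y\prec z$, then every element is beyond $x$ or before $z$.
\item $\C(g,h)$ is a finite chain. For any $k$, all but at most two of its points lie in $\C(g,k)\cup\C(k,h)$. In particular $\nu(gh)\le\nu(g)+\nu(h)+2$.
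\item If $y\in\E$ is beyond $x\in\Sigma$, then $x\prec y$.
\item $\Sigma$ is a free monoid, and $\C(1,w)=\{x:1\prec x\prec w\}$ for $w\in\Sigma$.
\item There is a finite set $F$ such that $G=F\Sigma F$, and such that any $g,g'\in G$ satisfy $g\alpha,g'\alpha\in\E$ for some $\alpha\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply \eqref{pp2}. For the last claim, consider the sign of $\pi(y^{-1}g)$.

(2) Distinct $x,y\in\C(g,h)$ lie in distinct cosets, and these belong to $\Y(g,h)$. If $xA<yA$, then $\pi(x^{-1}y)=K$ and $\pi(y^{-1}x)=-K$, so $x\prec y$. The second claim follows from (1).

(3) For $x=1$ this is the definition of $\Sigma$. Otherwise \eqref{pp}, applied to $y^{-1}x$ and $x^{-1}$, gives $\pi(y^{-1}x)=\pi(y^{-1})=-K$.

(4) Let $x\in\C(1,w)$. Applying \eqref{pp} to $x$ and $x^{-1}w$ gives $\pi(x)=\pi(w)=K$. So $1\prec x$, and $x\prec w$ by (3). The reverse inclusion is clear. Factorizations of $w$ into nontrivial elements of $\Sigma$ thus correspond to subsets of the finite chain $\C(1,w)$. Exactly one of them has indecomposable factors.

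(5) By (P1) there are $u,u'\notin A$ with $\pi(u)=\pi(u'^{-1})=0$, $\pi(u^{-1})=-K$ and $\pi(u')=K$. Let $i$ range over $\{0,\pm(2\theta+1)\}$. By \eqref{pp}, any $g$ satisfies $gf^iu\in\E$ for at least two values of $i$. If $y\in\E$ and $|i+\pi(y)|>\theta$, then $u'f^iy\in\Sigma$. Let $F$ consist of the elements $f^iu$, $u'f^i$ and their inverses.
\end{proof}

We call elements of $\Sigma$ \emph{words} and its free generators \emph{letters}. Let $\#w$ be the number of letters of $w$, so $\#w=\nu(w)+1$ for $w\ne1$. On $\Sigma$, the order $\prec$ is the prefix order. There are at least two letters. Otherwise finitely many cosets of cyclic subgroups would cover $G$, and $G$ would be virtually cyclic by Neumann's lemma. Fix distinct letters $a,b$. A \emph{code} is a set of pairwise incomparable words.

\begin{lem}\label{kraft}
\begin{enumerate}
\item Every code has weight at most $1$.
\item For finite $S\subset\Sigma$, the set $S\{a,b\}$ contains a code with at least $|S|$ elements.
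\item $|B(n)|\le C\e^{\omega n}$. Also $\wt(B(n))$ and $\wt\{g:\nu(g)\le n\}$ are at most $C(n+1)$.
\item If $\mathcal L\subset\Sigma$ is a chain, then $\wt\{xw:x\in\mathcal L,\ \#w\le k\}\le k+C$.
\item If $\mathcal X$ is a code, $T\subseteq\mathcal X\Sigma$, and $|T\cap x\Sigma|\le N$ for all $x\in\mathcal X$, then $\wt(T)\le C(1+\ln N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A code $S\ne\{1\}$ freely generates a monoid, so $P(s)\ge\sum_k(\sum_{w\in S}\e^{-s|w|})^k$. The left side is finite for $s>\omega$. Let $s\downarrow\omega$.

(2) The prefixes of the words in $S\{a,b\}$ form a finite rooted tree in which each vertex of $S$ has at least two children. This tree has at least $|S|$ leaves, and its leaves form a code in $S\{a,b\}$.

(3) Parts (1) and (2) give $|\Sigma\cap B(n)|\le C\e^{\omega n}$. The words with a given number of letters form a code. Now use $G=F\Sigma F$.

(4) We may assume that $\mathcal L$ is closed under prefixes. For $x\in\mathcal L$ choose a word in $\{xa,xb\}\setminus\mathcal L$. These words form a code, so $\wt(\mathcal L)\le C$. For each $j\ge1$, the words having exactly $j$ letters after their longest prefix in $\mathcal L$ also form a code.

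(5) Let $m(x)$ be the supremum of the weights of codes in $x\Sigma$. By (1), $\sum_{x\in\mathcal X}m(x)\le1$. List $T\cap x\Sigma$ as $w_1,w_2,\dots$ by increasing length. By (2), $j\e^{-\omega|w_j|}\le Cm(x)$. Sum over $j$ and $x$.
\end{proof}

\subsection{A critical gap criterion}

\begin{lem}\label{crit}
There is $c_0>0$ with the following property. If $\omega<s\le\omega+1$ and $P_{G/H'}(s)\le\chi$ for all conjugates $H'$ of $H$, then $\omega_{G/H}\le s-c_0/\chi$.
\end{lem}

\begin{proof}
Give the right cosets the quotient distance. The hypothesis says that $\sum_{q'}\e^{-sd(q,q')}\le\chi$ for every coset $q$. Let $Z$ be a set of shortest coset representatives. For $z\in Z$ with track $(z_i)$, and for $t>0$,
\[
\e^{t|z|}=\sum_{I\subseteq\{1,\dots,m\}}\ \prod_{i\in I}\bigl(\e^{t(t_i-t_{i-1})}-1\bigr).
\]
For $I=\{i_1<\dots<i_k\}$, record the cosets $q_l=Hz_{i_l-1}$, the steps $v_l=z_{i_l-1}^{-1}z_{i_l}\in\mathcal O$, and $q_{k+1}=Hz$. Then
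\[
|z|\ge d(H,q_1)+\sum_{l=1}^k\bigl(|v_l|+d(q_lv_l,q_{l+1})\bigr)-(2k+1)M.
\]
The record determines $z$. Since $z$ is shortest in its coset, $\bigl||Hz_i|-t_i\bigr|\le M$. So at most $C^k$ sets $I$ give the same record. Summing over records,
\[
P_{G/H}(s-t)\le C\chi\sum_{k\ge0}\Bigl(C\chi\sum_{v\in\mathcal O}\e^{-s|v|}\bigl(\e^{t(|v|+M)}-1\bigr)\Bigr)^k .
\]
The inner sum is at most $Ct$ when $t\le(\omega-s_0)/2$. As $\chi\ge1$, the series converges for $t=c_0/\chi$ if $c_0$ is small.
\end{proof}

The case $H=1$, together with Lemma~\ref{kraft}(3), gives
\begin{equation}\label{pole}
c_0/t\le P(\omega+t)\le C/t\qquad(0<t\le1).
\end{equation}
Let $\chi_R(s)$ be the supremum of $P_{G/H}(s)$ over all $R$-confined $H$. For $0<t\le1$, the lemma gives
\begin{equation}\label{goal}
t\,\chi_R(\omega+t)\le c_0/2\quad\Longrightarrow\quad\gap(R)\ge t.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{peg}]
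The upper bound is Lemma~\ref{kraft}(3). By \eqref{pole} there is $c_1>0$ such that $|B(N)|\ge c_1\e^{\omega N}$ for arbitrarily large $N$. Fix $n$ and take such an $N\gg n$. For $g\in B(N)\setminus B(n)$, choose $i$ with $t_{i-1}\le n<t_i$ and write $g=g_{i-1}vg'$ with $v=g_{i-1}^{-1}g_i$. For some integer $0\le j\le|v|+M$,
\[
|g_{i-1}|\le n-j+M,\qquad|g'|\le N-n+j-|v|+2M+1.
\]
So at most $C(|v|+1)\e^{-\omega|v|}\e^{\omega N}$ elements $g$ give the same $v$. For a large constant $T$, those with $|v|>T$ therefore number at most $c_1\e^{\omega N}/2$. The others number at most $|B(n+M)|\,|B(T)|\,|B(N-n+M)|$. Hence $|B(n+M)|\ge c\,\e^{\omega n}$.
\end{proof}

Combining this with Lemmas~\ref{monoid}(5) and \ref{kraft}(2), we obtain:
\begin{equation}\label{bigcode}
\text{for large $\ell$, the ball $B(\ell)$ contains a code with at least $c\,\e^{\omega\ell}$ elements.}
\end{equation}

\section{Growth gaps in SCC actions}\label{s:gen}

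Loops inserted at different points of a track can give the same element of $H$. The following lemma limits how often this happens.

\begin{lem}\label{conj}
For all $p\ne1$ and $R\ge1$, we have $\wt\{w\in G:|w^{-1}pw|\le R\}\le CR$.
\end{lem}

\begin{proof}
Since $G=F\Sigma F$, we may conjugate $p$, add a constant to $R$, and count only $w\in\Sigma$. Let $\mathcal W$ be the set of words $w$ for which both $w^{-1}pw$ and its inverse lie in $U^-$.

\emph{Words in $\mathcal W$.} Let $w\in\mathcal W$ and $q=w^{-1}pw$. We claim that $v\mapsto v^{-1}qv$ is injective on $\Sigma$. For $v\in\Sigma\setminus\{1\}$, \eqref{pp} gives $qv\in U^-$, so
\begin{equation}\label{cj}
v^{-1}\in\C(v^{-1}qv,1).
\end{equation}
Suppose that $v\ne v'$ give the same conjugate. Then $v^{-1}$ and $v'^{-1}$ are comparable; this follows from \eqref{cj} if both are nontrivial, and is clear otherwise. After a swap, $u=v'v^{-1}$ lies in $\Sigma\setminus\{1\}$, and it commutes with $q$. Now \eqref{cj} puts every $u^{-k}$, $k\ge1$, in the finite set $\C(q,1)$. This contradiction proves the claim.

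So each $w\Sigma$ with $w\in\mathcal W$ contains at most $|B(R)|$ of the words being counted. Apply Lemma~\ref{kraft}(5) to the code of minimal elements of $\mathcal W$. The words being counted that lie in $\mathcal W$ have weight at most $CR$.

\emph{Words outside $\mathcal W$.} We first show that $L(p)=\{x\in G:x\prec px\}$ is a chain. For $x\in L(p)$, the sequence $p^jx$ is increasing. If $p^n$ is not beyond $x$, then $p^2x,\dots,p^{n-1}x\in\C(p^n,p^nx)$ by Lemma~\ref{monoid}(1), so $n-2\le\nu(x)$. Likewise, if $p^{-n}$ is not before $x$, then $n-2\le\nu(x^{-1})$. Hence any two points of $L(p)$ lie in $\C(p^{-n},p^n)$ for large $n$, and are comparable.

Let $w\notin\mathcal W$ have $k\ge5$ letters, and let $w_j$ be its prefix with $j$ letters. Inverting $p$ if necessary, assume that $pw$ is not before $w$. Then $pw$ is beyond $w_{k-2}$, so $w_{k-4},w_{k-3},w_{k-2}\in\C(1,pw)$. One of these three, say $x$, lies in $\C(1,p)\cup\C(p,pw)$. If $x\in\C(p,pw)$, then $p^{-1}x$ is another prefix of $w$, so $x\in L(p)\cup L(p^{-1})$.

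Thus every word outside $\mathcal W$ arises by appending at most four letters to a word in one of the chains $\{1\}$, $\C(1,p^{\pm1})$, $L(p^{\pm1})$. By Lemma~\ref{kraft}(4), $\wt(\Sigma\setminus\mathcal W)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $H$ be $R$-confined. For each $x\in G$ choose $p(x)\in B(R)\setminus\{1\}$ with $xp(x)x^{-1}\in H$. Let $Z$ be a set of shortest coset representatives. For $z\in Z$ with track $z_0,\dots,z_m$, put $h_i=z_ip(z_i)z_i^{-1}$. For a small $\epsilon>0$ set
\[
t=\epsilon^4R^{-1}\e^{-\omega R},\qquad s=\omega+t,\qquad k=\epsilon/t,\qquad N=\e^{\omega R}/\epsilon .
\]
We split $P_{G/H}(s)=\sum_{z\in Z}\e^{-s|z|}$ into three parts.

\emph{Elements with $m\le k$.} By Lemma~\ref{track}, the sum of $\e^{-s_0|z|}$ over elements whose track has $m$ steps is at most $C^m$. So for a large constant $\lambda$, the elements with $m\le k$ and $|z|>\lambda k$ have weight at most $1$. Since $\wt(B(\lambda k))\le Ck$, this part is at most $C\epsilon/t$.

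\emph{Elements with at least $N$ distinct $h_i$.} Each $h_iz=z_ip(z_i)z_i^{-1}z$ lies in $Hz$ and has length at most $|z|+R+2M$. The cosets $Hz$ are disjoint, so this part is at most $C\e^{sR}P(s)/N\le C\epsilon/t$.

\emph{The remaining elements.} By Cauchy--Schwarz, each has at least $k^2/(2N)$ pairs $i\le j$ with $h_i=h_j$. Such a pair gives a $3M$-tight factorization $z=xwy$ with $x=z_i$, $xw=z_j$ and $w^{-1}p(x)w=p(z_j)\in B(R)$. Each triple $(x,w,y)$ arises boundedly often. By Lemma~\ref{conj}, this part is at most $CNk^{-2}RP(s)^2\le C\epsilon/t$.

Hence $t\chi_R(\omega+t)\le C\epsilon$, and \eqref{goal} applies when $\epsilon$ is a small constant.
\end{proof}

\section{Sharp gaps in the presence of contracting elements}\label{s:con}

Put $\kappa=1/2$ if the action is cobounded, and $\kappa=1$ otherwise. In both cases every $p\in B(R)$ can be written as $p=uv^{-1}$ with $|u|,|v|\le\kappa R+C$.

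\subsection{Exchanging paths}
This subsection does not need a contracting element.

\begin{defn}
A nonempty set $\T\subseteq\Sigma$ that is closed under prefixes is \emph{$r$-porous} if every element of $G$ lies within distance $r$ of $\E\setminus\T$. Let $\Lambda(r)$ be the supremum of the weights of $r$-porous sets.
\end{defn}

\begin{prop}\label{flip}
Let $\sigma\in\Sigma$ and $\Delta\ge0$. Let $\mathcal N$ be the set of words having a factorization $x\sigma x'$ in $\Sigma$ that is not $\Delta$-tight. Then for integers $N\ge1$ and $\omega<s\le\omega+1$,
\[
\chi_R(s)\le C\e^{s\Delta}\Bigl(N\Lambda(\kappa R+|\sigma|+C)+\frac{P(s)}N\Bigr)+C\sum_{z\in\mathcal N}\e^{-s|z|}.
\]
\end{prop}

\begin{proof}
Write each shortest coset representative as $\alpha z\beta$ with $\alpha,\beta\in F$ and $z\in\Sigma$. For fixed $\alpha,\beta$, the words $z$ lie in distinct right cosets of a conjugate of $H$. So it suffices to bound $\sum_{z\in Z}\e^{-s|z|}$, where $Z\subseteq\Sigma\setminus\mathcal N$ meets each right coset of an $R$-confined subgroup $H$ at most once.

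For $x\in\Sigma$, call a word $y$ \emph{$x$-redundant} if some word $y'$ incomparable with $y$ satisfies $Hxy'=Hxy$ and $|xy'|\le|xy|$. Let $\T_x$ be the set of words with no prefix $y\sigma$ such that $y$ is $x$-redundant.

We claim that $\T_x$ is $(\kappa R+|\sigma|+C)$-porous. Given $g\in G$, choose $p=uv^{-1}\in B(R)\setminus\{1\}$ as above with $Hxgp=Hxg$. Choose $\alpha\in F$ such that $y=gu\alpha$ and $y'=gv\alpha$ lie in $\E$. Then $y\ne y'$ and $Hxy=Hxy'$. If $y$ or $y'$ is outside $\Sigma$, it is a point of $\E\setminus\T_x$ close enough to $g$. Otherwise $ya'$ and $y'a'$ are incomparable for some $a'\in\{a,b\}$. One of them is $x$-redundant, and appending $\sigma$ to it gives the required point.

Now parse $z\in Z$, starting from $x_0=1$. If $x_k^{-1}z\in\T_{x_k}$, stop. Otherwise let $y_{k+1}\sigma$ be the shortest prefix of $x_k^{-1}z$ outside $\T_{x_k}$, and put $x_{k+1}=x_ky_{k+1}\sigma$. By induction on $k$, the possible values of $x_k$ form a code.

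Suppose that the parsing stops at some $k<N$. Then $z=x_kw$ with $w\in\T_{x_k}$, and this factorization is $\Delta$-tight because $z\notin\mathcal N$. By Lemma~\ref{kraft}(1), these words contribute at most $\e^{s\Delta}N\Lambda(\kappa R+|\sigma|+C)$.

Otherwise, for each $i\le N$, replace $y_i$ in $z$ by a word $y_i'$ witnessing its redundancy. The result lies in $Hz$, and it has length at most $|z|+\Delta$ because $z\notin\mathcal N$. It has the prefix $x_{i-1}$ but not the prefix $x_i$, so the $N$ results are distinct. These words $z$ therefore contribute at most $\e^{s\Delta}P(s)/N$.
\end{proof}

\subsection{The weight of porous sets}
For $\T$ porous and $x\in\Sigma$, put
\[
\rho(x)=\inf\{|y|:y\in\Sigma,\ xy\notin\T\}.
\]
For the rest of this section assume that there is a contracting element. By (P4) there is $D_1$ such that
\begin{equation}\label{tight}
d(g,x)+d(x,h)\le d(g,h)+D_1\qquad(x\in\C(g,h)).
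\end{equation}
In particular $|x|+|y|\le|xy|+D_1$ for all words $x,y$. It follows that a word has boundedly many prefixes with length in any given unit interval.

\begin{lem}\label{por1}
$\Lambda(r)\le C\e^{\omega r}$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{moment}
\sum_{u\in\Sigma,\ \#u\le3}(|u|+1)\e^{-\omega|u|}<\infty.
\end{equation}
A word $z$ has at most $C(|z|+1)$ letters. In a factorization $z=xuy$ we have $|u|\le|xu|-|x|+D_1$. By telescoping, the sum of $|u|+1$ over all factorizations with $\#u\le3$ is at most $C(|z|+1)$. Hence
\[
\Bigl(\sum_{x\in\Sigma}\e^{-s|x|}\Bigr)^2\sum_{\#u\le3}(|u|+1)\e^{-s|u|}\le C\sum_z(|z|+1)\e^{-s|z|}\le\frac C{(s-\omega)^2}.
\]
The first factor is at least $c(s-\omega)^{-2}$ by \eqref{pole}. Letting $s\downarrow\omega$ proves \eqref{moment}.

Let $\T$ be $r$-porous. Next we show that
\begin{equation}\label{layer}
\wt\{x\in\T:\rho(x)\le n\}\le C\e^{\omega n}.
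\end{equation}
Such an $x$ is a prefix of a minimal word $\bar y$ of $\Sigma\setminus\T$ with $|\bar y|\le|x|+n+C$. For fixed $\bar y$, these prefixes have total weight at most $C\e^{\omega n}\e^{-\omega|\bar y|}$. The words $\bar y$ form a code, so \eqref{layer} follows.

Let $\T_k=\{x\in\T:\#x\le k\}$, which has finite weight. For $x\in\T_k$ choose $y\in\E\setminus\T$ with $d(x,y)\le r$. Let $x_0$ be the longest prefix of $x$ that $y$ is beyond, or $x_0=1$ if there is none. Write $x=x_0uv$ with $\#u=\min(3,\#(x_0^{-1}x))$. If $v\ne1$, then $x_0u\in\C(y,x)$ by Lemma~\ref{monoid}(1). So in all cases
\[
d(y,x_0u)+|v|\le r+D_1 .
\]
If $y$ is beyond no prefix of $x$, then $x=uv$ with $|v|\le r+D_1$. These words have weight at most $C(r+1)$. Otherwise $x_0\prec y$ by Lemma~\ref{monoid}(3), so $\rho(x_0)\le d(x_0,y)$ and
\[
|v|\le r-\rho(x_0)+|u|+D_1 .
\]
Summing over $v$ with Lemma~\ref{kraft}(3), we get
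\[
\wt(\T_k)\le C(r+1)+C\sum_{x_0\in\T_k}\e^{-\omega|x_0|}\sum_{\#u\le3}\e^{-\omega|u|}\bigl(r-\rho(x_0)+|u|+D_1+1\bigr)_+ .
\]
By \eqref{moment}, there is a constant $T$ such that the terms with $\rho(x_0)>r+T$ contribute at most $\wt(\T_k)/2$. By \eqref{moment} and \eqref{layer}, the other terms contribute at most $C\sum_{j\ge0}(j+1)\e^{\omega(r+T-j)}$. Thus $\wt(\T_k)\le C\e^{\omega r}$ for every $k$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{main}(2) and (4)]
Take $\sigma=1$ and $\Delta=D_1$ in Proposition~\ref{flip}, so that $\mathcal N=\emptyset$. For $t=N^{-2}\e^{-\kappa\omega R}$, Lemma~\ref{por1} and \eqref{pole} give $t\chi_R(\omega+t)\le C/N$. Take $N$ to be a large constant and apply \eqref{goal}.
\end{proof}

\section{Growth gaps in cobounded actions}\label{s:cob}

In this section the action is cobounded, and \eqref{tight} is no longer available. The set $\mathcal O$ is finite, so $\nu(g)\le C(|g|+1)$.

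\subsection{Genericity of linear progress}

\begin{lem}\label{visit}
For each $\eta>0$ there is $D$ with the following property. If $g_0,\dots,g_m$ has steps in $\mathcal O$, then all but at most $\eta m$ points of $\C(g_0,g_m)$ lie within $D$ of this sequence.
\end{lem}

\begin{proof}
Cut the sequence into blocks of $L\ge2/\eta$ steps, the last possibly shorter. By Lemma~\ref{monoid}(2), all but $2m/L$ points of $\C(g_0,g_m)$ lie in $\C(g',g'')$ for a block with ends $g',g''$. Up to translation there are finitely many such sets, and each is finite.
\end{proof}

\begin{lem}\label{slow}
There are $\epsilon_0,\delta>0$ such that $\mathcal S=\{g:\nu(g)\le\epsilon_0|g|\}$ satisfies $\wt(\mathcal S\setminus B(n))\le C\e^{-\delta n}$.
\end{lem}

\begin{proof}
Fix a small $\epsilon>0$. Call $w\in B(n)$ of \emph{type I} if $\nu(w)\le3\epsilon n$. By Lemma~\ref{kraft}(3),
\[
\sum_{n=N}^{2N-1}\e^{-\omega n}|\{w\in B(n):\nu(w)\le6\epsilon N\}|\le C(\epsilon N+1).
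\]
So for arbitrarily large $n$ there are at most $C\epsilon\,\e^{\omega n}$ elements of type I.

Call $w\in B(n)$ of \emph{type II after $g$} if $\nu(gw)<\nu(g)+\nu(w)-\epsilon n$. Put $u=g^{-1}$. The sets $\C(u,1)$ and $\C(1,w)$ are disjoint, so Lemma~\ref{monoid}(2) gives, for $w$ of type II,
\[
|\C(u,1)\cap\C(w,1)|+|\C(1,u)\cap\C(1,w)|\ge\epsilon n-4.
\]
The first intersection is a final segment of $\C(u,1)$, and the second is an initial segment of $\C(1,u)$. Each has at most $Cn$ points. Hence both lie in a set $Q_g$ that has at most $Cn$ points and does not depend on $w$.

For large $n$, Lemma~\ref{visit} with $\eta=\epsilon/4$ shows that at least $\epsilon n/5$ points of $Q_g$ lie within $D$ of the track of $w$. At most $C_\epsilon\sqrt n$ of them lie in $B(\sqrt n)$. Thus $w\in Q_gB(n-\sqrt n+C_\epsilon)$. So at most $\zeta_n\e^{\omega n}$ elements are of type II after $g$, where $\zeta_n\to0$ uniformly in $g$.

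There is a constant $M'$ such that each $g\in B(m(n-M'))$ is a product $w_1\cdots w_m$ of elements of $B(n)$. Consider how each factor changes the value of $\nu$ on the partial product preceding it. A factor of neither type adds at least $2\epsilon n$. A factor of type I only removes at most $\epsilon n$. Any factor removes at most $Cn$. So there is $\beta=\beta(\epsilon)>0$ such that $\nu(g)<\epsilon mn/4$ forces at least $m/2$ factors of type I or at least $\beta m$ factors of type II. The number of such $g$ is at most
\[
C^m\bigl((C\epsilon)^{m/2}+\zeta_n^{\beta m}\bigr)\e^{\omega nm}.
\]
Choose $\epsilon$ small and then $n$ large, so that this is at most $2^{1-m}\e^{\omega m(n-M')}$ for all $m$. With $\epsilon_0=\epsilon/5$ we get $\omega_{\mathcal S}<\omega$, which proves the lemma.
\end{proof}

\subsection{The weight of porous sets}

\begin{lem}\label{por2}
$\Lambda(r)\le\e^{(\omega+o(1))r}$ as $r\to\infty$.
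\end{lem}

\begin{proof}
Fix a small $\epsilon>0$, let $r$ be large, and let $\T$ be $r$-porous. Put $\ell=\epsilon r$ and $k=\lceil\epsilon^2r\rceil$, so that $k|a|\le\ell/8$. By \eqref{bigcode} there is a code $V_0\subset B(\ell)\setminus B(\ell/2)$ of weight at least $c$. The code $V=a^kV_0$ has weight $\mu$ with $c\,\e^{-\omega k|a|}\le\mu\le1$. Write $d_\T(g)=d(g,\E\setminus\T)\le r$. Call a word $w$ \emph{exposed} if $\rho(w)\le r+2\ell$.

We claim that if $w$ is not exposed and $v\in V$, then
\begin{equation}\label{climb}
d_\T(wv)\ge d_\T(w)+\ell/4.
\end{equation}
Let $y\in\E\setminus\T$ be closest to $wv$. Then $d(w,y)\le r+2\ell$, so $y$ is not beyond $w$, by Lemma~\ref{monoid}(3). Hence $wa^j\in\C(y,wv)$ for $2\le j\le k$. The track from $y$ to $wv$ has at most $r+1$ steps. By Lemma~\ref{visit} with $\eta=\epsilon^2/2$, it passes within $D$ of one of these points $wa^j$. Therefore
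\[
d(y,wv)\ge d(y,wa^j)+d(wa^j,wv)-2D-2M\ge d_\T(w)+\ell/2-k|a|-2D-2M,
\]
which proves \eqref{climb}.

Fix $x\in\T$ and put $J=\lceil4/\epsilon\rceil+1$. By \eqref{climb}, each sequence $x,xv_1,xv_1v_2,\dots$ with $v_i\in V$ reaches an exposed word within $J$ steps. The words $v_1\cdots v_j$ at which this first happens form a code. Its weight is at least $\mu^J$, as one sees by choosing the $v_i$ independently with probabilities $\e^{-\omega|v|}/\mu$. Extend each of these words by a word witnessing that $xv_1\cdots v_j$ is exposed. We obtain a code $Y_x\subset B(Cr)$ with
\[
xY_x\cap\T=\emptyset,\qquad\wt(Y_x)\ge\mu^J\e^{-\omega(r+2\ell)}\ge c_\epsilon\e^{-(\omega+C\epsilon)r}.
\]
All words of $Y_x$ have fewer than $k_0$ letters, for some $k_0\le Cr$ independent of $x$.

Let $x$ range over the words of $\T$ with $\#x$ in a fixed class modulo $k_0$. Then the sets $xY_x$ are disjoint and their union is a code. Indeed, suppose that $xy$ and $x'y'$ are comparable or equal, with $x\prec x'$. Then $\#x'\ge\#x+k_0$, so $xy$ is a prefix of $x'\in\T$, which is impossible. Lemma~\ref{kraft}(1) now gives $\wt(\T)\le C_\epsilon r\,\e^{(\omega+C\epsilon)r}$.
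\end{proof}

\subsection{Completion of the lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}(3)]
Fix a small $\epsilon>0$. Choose $\eta\le\min(\epsilon_0/2,\,\delta\epsilon/(2\omega))$, and let $D$ be given by Lemma~\ref{visit}. For large $R$, apply Proposition~\ref{flip} with
\[
k=\lceil\epsilon R\rceil,\qquad\sigma=a^k,\qquad\Delta=2k|a|+2D+2M .
\]
Let $z\in\mathcal N$, and let $z=x\sigma x'$ fail to be $\Delta$-tight. Then none of the prefixes $xa^j$, $0\le j\le k$, lies within $D$ of the track $(g_i)$ of $z$. Let $z_1\prec x$ and $z_2\succ x\sigma$ be the nearest prefixes of $z$ that do, and let them lie within $D$ of $g_i$ and $g_j$. Put $w=z_1^{-1}z_2$, so that $\nu(w)\ge k$.

All but $C_\epsilon$ points of $\C(z_1,z_2)$ lie in $\C(g_i,g_j)$, and none is within $D$ of the track. So $\nu(w)\le\eta|w|+C_\epsilon$ by Lemma~\ref{visit}. For large $R$ this gives $k\le\nu(w)\le2\eta|w|$. Hence $w\in\mathcal S$ and $|w|\ge\omega R/\delta$. According to the order of $i$ and $j$, the word $z$ has a $C_\epsilon$-tight factorization $gwg'$ or $gw^{-1}g'$. By Lemma~\ref{slow},
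\[
\sum_{z\in\mathcal N}\e^{-s|z|}\le C_\epsilon P(s)^2\e^{-\omega R}.
\]
By Lemma~\ref{por2}, there is $C_1$, independent of $\epsilon$, such that for large $R$
\[
\e^{s\Delta}\le\e^{C_1\epsilon R},\qquad\Lambda(R/2+|\sigma|+C)\le\e^{(\omega/2+C_1\epsilon)R}.
\]
Take $N=\lceil\e^{2C_1\epsilon R}\rceil$ and $t=N^{-2}\e^{-(\omega/2+C_1\epsilon)R}$. Then
\[
t\chi_R(\omega+t)\le C\e^{-C_1\epsilon R}+C_\epsilon\e^{-\omega R}/t .
\]
This tends to $0$ as $R\to\infty$, provided $5C_1\epsilon<\omega/2$. Apply \eqref{goal}, and then let $\epsilon\to0$.
\end{proof}

\section{Optimality of the gaps}\label{s:sharp}

\begin{lem}\label{avoid}
Let $\mathcal R\subseteq G$ meet each right coset of $H$ at most once, and let $\mathcal R\cap\Sigma$ be closed under products. Suppose that each $g\notin\mathcal R$ has an $L$-tight factorization $g_1wg_2$ with $w$ in a nonempty set $\mathcal B$. Then $\omega-\omega_{G/H}\le C_L\wt(\mathcal B)$.
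\end{lem}

\begin{proof}
By Lemma~\ref{kraft}(3), $|B(\ell)\setminus\mathcal R|\le C_L\ell\wt(\mathcal B)\e^{\omega\ell}$ for $\ell\ge1$. Take $\ell=c_L/\wt(\mathcal B)$ with $c_L$ small. We may assume that $\ell$ is large, since otherwise the claim is trivial. By \eqref{bigcode}, $\mathcal R\cap B(\ell)$ contains a code with at least $c\,\e^{\omega\ell}$ elements. The free monoid it generates lies in $\mathcal R$, so $\omega_{G/H}\ge\ell^{-1}\ln(c\,\e^{\omega\ell})\ge\omega-C/\ell$.
\end{proof}

\subsection{Quotients by high powers}
Let $n>12\theta$ be odd, and let $H_n$ be the normal closure of $f^n$. Call $g$ \emph{reduced} if $|\pr{1,g}Y|<n/2$ for all $Y$.

\begin{lem}\label{green}
Distinct reduced elements lie in distinct cosets of $H_n$. A product of reduced words of $\Sigma$ is reduced.
\end{lem}

\begin{proof}
For $Y=xA$ put $R_Y=x\langle f^n\rangle x^{-1}$ and $\Omega_Y=\{g:|\pr{1,g}Y|>n/2\}$. The group $R_Y$ shifts $\pr{1,g}Y$ by the multiples of $n$. So its nontrivial elements map $G\setminus\Omega_Y$ into $\Omega_Y$.

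Call $Y$ \emph{reduced} if $|\pr{1,Y}W|<n/2$ for all $W\ne Y$. If $g\in\Omega_Y\cap\Omega_W$ and $Y<W$ in $\Y(1,g)$, then $\pr{1,W}Y=\pr{1,g}Y$, so $W$ is not reduced. Hence the sets $\Omega_Y$ with $Y$ reduced are disjoint. Let $H'$ be generated by the corresponding groups $R_Y$. By ping-pong, a nontrivial element of $H'$ sends each reduced element to a non-reduced one.

We show that each coset $H'g$ contains a reduced element. Put $\phi(j)=(|j|-2\theta)_+$, and choose $g$ in its coset to minimize the integer $\Phi(g)=\sum_W\phi(\pr{1,g}W)$. Suppose that $g$ is not reduced, and let $Y$ be the first member of $\Y(1,g)$ with $g\in\Omega_Y$. Then $Y$ is reduced. Indeed, $|\pr{1,Y}W|>n/2$ would give $\pr{Y,g}W=0$ by Lemma~\ref{order}(1), and hence $g\in\Omega_W$ and $W<Y$.

Choose $g'\in R_Yg$ outside $\Omega_Y$. Since $R_Y$ fixes $Y$ and permutes the other cosets, the sum
\[
\Psi=\sum_{W\ne Y}\bigl(\phi(\pr{1,Y}W)+\phi(\pr{Y,g}W)\bigr)
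\]
is unchanged when $g$ is replaced by $g'$. By Lemma~\ref{order}(1), $\Phi(g)=\phi(\pr{1,g}Y)+\Psi$. If $Y\in\Y(1,g')$, the same formula holds for $g'$, and so $\Phi(g')<\Phi(g)$. Otherwise Lemma~\ref{order}(3), together with $\phi(i+j)\le\phi(i)+\phi(j)+2\theta$, gives $\Phi(g')\le\Psi+4\theta<\Phi(g)$. Both cases contradict minimality.

If $g$ is reduced, so is the coset $gA$, and hence $gf^ng^{-1}\in H'$. It follows that $H'$ contains every conjugate of $f^n$. So $H'=H_n$, which proves the first claim.

For nontrivial reduced words $x,y$ we have $\pr{1,xy}{xA}=2K<n/2$. For $W\ne xA$, Lemma~\ref{order}(1) shows that $\pr{1,xy}W$ equals $\pr{1,x}W$ or $\pr{x,xy}W$. So $xy$ is reduced.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{main}(3) and (4)]
Let $\tau=\lim|f^k|/k$, so that $|f^k|\ge\tau|k|$. By (P3), $|\pr{1,v}Y|$ is bounded for $v$ in the finite set $\mathcal O$. Hence $k=\pr{1,f^k}A\le C(|f^k|+1)$, and $\tau>0$. Let $n$ be the largest odd integer with $|f^n|\le R$. Then $H_n$ is $R$-confined and $\tau n=R-o(R)$. We apply Lemma~\ref{avoid} to the set $\mathcal R$ of reduced elements.

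If there is a contracting element, (P4) gives $|f^k|\le\tau|k|+D_0$, so $\tau n\ge R-C$. It also allows us to take $\mathcal B=\{f^k:|k|>n/2\}$, which has weight at most $C\e^{-\omega R/2}$. This proves (4).

In general, fix $\epsilon\in(0,1/2)$ and let $n$ be large. Let $|\pr{1,g}Y|>n/2$. On the track of $g$, let $(g_i,g_{i+1})$ and $(g_{j-1},g_j)$ be the first and last steps on which $\pi_Y$ changes. Thus $\pr{g_i,g_j}Y=\pr{1,g}Y$.

We claim that $\nu(g_i^{-1}g_j)\le C$. Let $x\in\C(g_i,g_j)$ and $W=xA$. Then $W\ne Y$, since $2K<n/2$. Suppose that $W<Y$ in $\Y(g_i,g_j)$. Then $\pr{g_i,Y}W=2K$ and $\pr{W,g_{i+1}}Y=\pr{g_i,g_{i+1}}Y\ne0$. By (P2), $|\pr{Y,g_{i+1}}W|\le\theta$, so $|\pr{g_i,g_{i+1}}W|>\theta$. By (P3) there are boundedly many such $W$. The case $Y<W$ is symmetric, and the claim follows.

Put $L=\omega\tau/\delta$. If $d(g_i,g_j)>Ln$, then $g_i^{-1}g_j\in\mathcal S\setminus B(Ln)$. Otherwise cut the track between $g_i$ and $g_j$ into at most $\epsilon n/\theta$ blocks, each with at most $C_\epsilon$ steps. Call a block with ends $g',g''$ \emph{large} if $|\pr{g',g''}Y|>\theta$. The other blocks contribute at most $\epsilon n$ to $|\pr{1,g}Y|$. By (P3), the ends of a large block lie within $C_\epsilon$ of their images under $\pi_Y$. The start of the first large block and the end of the last one therefore give a $C_\epsilon$-tight factorization of $g$ with middle term $f^k$, where $|k|\ge(1/2-\epsilon)n$.

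So we may take
\[
\mathcal B=(\mathcal S\setminus B(Ln))\cup\{f^k:|k|\ge(1/2-\epsilon)n\}.
\]
By Lemma~\ref{slow}, $\wt(\mathcal B)\le C\e^{-(1/2-\epsilon)\omega\tau n}$. Since $\epsilon$ is arbitrary, this proves (3).
\end{proof}

\subsection{An action on a tree}

\begin{proof}[Proof of the second assertion of Theorem~\ref{main}(2)]
Attach a circle of length $j$ to the ray $[0,\infty)$ at each integer $j\ge1$. Let $X$ be the universal cover of this graph, and let $G$ be its fundamental group based at $0$. Then $X$ is a locally finite tree, and $G$ is free on generators $a_j$ with $|a_j|=3j$. Every nontrivial element is contracting, and $0<\omega<\infty$. A freely reduced product $a_{j_1}^{\pm1}\cdots a_{j_k}^{\pm1}$ has length at least $\sum_ij_i+2\max_ij_i$.

Choose $J$ with $2\sum_{j>J}\e^{-\omega j/2}\le1/2$, and let $G'=\langle a_j:j>J\rangle$. The Poincar\'e series of $G'$ converges at $\omega/2$. The set $\mathcal O_{2J,2J}$ lies in finitely many two-sided translates of $G'$. So the action is SCC.

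For $j>J$, the normal closure $H$ of $a_j$ is $3j$-confined. The subgroup $\mathcal R=\langle a_i:i\ne j\rangle$ injects into $G/H$. Let $\mathcal B$ be the set of elements of $G'$ that involve $a_j$. Each $g\notin\mathcal R$ has a $4J$-tight factorization with middle term in $\mathcal B$: take a maximal subword in the generators of $G'$ that contains $a_j^{\pm1}$. Moreover,
\[
\wt(\mathcal B)\le\e^{-3\omega j}\sum_{k\ge1}2k\,2^{1-k}.
\]
Lemma~\ref{avoid} gives $\gap(3j)\le C\e^{-3\omega j}$. Since $\gap$ is non-increasing, $\gap(R)\le C\e^{-\omega R}$ for all large $R$.
\end{proof}

\begin{thebibliography}{DY26b}
\bibitem[AN]{AN} M. Aizenman and C. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984).
\bibitem[AC]{AC} Y. Antol\'in and L. Ciobanu, \emph{Formal conjugacy growth in acylindrically hyperbolic groups}, arXiv:1508.06229.
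\bibitem[ACT]{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).
\bibitem[AL]{AL} G. Arzhantseva and I. Lysenok, \emph{Growth tightness for word hyperbolic groups}, Math. Z. 241 (2002).
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, arXiv:1711.08722.
\bibitem[CGYZ]{CGYZ} I. Choi, I. Gekhtman, W. Yang and T. Zheng, \emph{Confined subgroups in groups with contracting elements}, arXiv:2405.09070.
\bibitem[CS]{CS} I. Choi and D. Seo, \emph{Percolation in acylindrically hyperbolic groups}, arXiv:2508.08932.
\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
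\bibitem[DY24]{DY24} L. Ding and W. Yang, \emph{Growth gaps for quotients by confined subgroups}, with an appendix by L. Ding and K. Liu, arXiv:2409.10268.
\bibitem[DY26a]{DY26a} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.
\bibitem[DY26b]{DY26b} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.
\bibitem[FS]{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, arXiv:2002.10278.
\bibitem[GS]{GS} A. Goldsborough and A. Sisto, \emph{Markov chains on hyperbolic-like groups and quasi-isometries}, arXiv:2111.09837.
\bibitem[GH]{GH} R. Grigorchuk and P. de la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems 3 (1997).
\bibitem[Hu]{Hull} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. 10 (2016).
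\bibitem[Os]{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[Sa]{Sab} S. Sabourau, \emph{Growth of quotients of groups acting by isometries on Gromov hyperbolic spaces}, arXiv:1212.6611.
\bibitem[Y]{Y} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, arXiv:1612.03648.
\end{thebibliography}
\end{document}
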